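# Uniformly Optimal Convex Optimization under Unknown Anisotropic Smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uniformly optimal first-order methods adapt to an unknown Hölder exponent and an unknown smoothness constant. We replace the constant by an unknown positive semidefinite matrix $A$. We determine the deterministic oracle complexity of the resulting class, up to a universal constant factor, for every spectrum, exponent, dimension and accuracy. One method attains all these complexities simultaneously. It uses one subgradient per iteration and no function values. Its only input is a length scale, which enters through an additive logarithm. In particular, smooth convex functions can be minimized at the dimension-free rate $\operatorname{tr}(A)R^2/T^3$, and nonsmooth ones at the rate $\sqrt{\operatorname{tr}A}\,R/T$, without knowing $A$.

## 1. Introduction

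Lan [4], Nesterov [5], and Li and Lan [1] sought a single method that is optimal for whichever class the objective happens to belong to. Their classes measure curvature by one number, so a function that curves in a few directions gets the same guarantee as one that curves in all of them. On quadratics, conjugate gradients does much better, because it adapts to the whole spectrum of the Hessian. We show that such adaptation is possible for general convex functions, smooth or not, and we determine its exact extent.

### 1.1 Results

Write $\|u\|_A^2=u^\top Au$ and $\log_+=\max\{\log,0\}$. The starting point is $x_0=0$. Throughout, $C$ denotes a universal constant that may change from line to line.

Let $A\succeq0$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_d$, and let $\nu\in[0,1]$. Let $\mathcal F(A,\nu,R)$ be the class of convex $f:\mathbb R^d\to\mathbb R$ that have a minimizer of Euclidean norm at most $R$ and satisfy

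$$f(y)-f(x)-\langle g,y-x\rangle\le\|y-x\|_A^{1+\nu}\qquad\text{for all }x,y\text{ and }g\in\partial f(x).\tag{1}$$

The usual Hölder classes are those in which $A$ is a multiple of $I$. For an accuracy $\varepsilon>0$, define

$$Q(\lambda)=\Big(\frac{(R\sqrt\lambda)^{1+\nu}}{\varepsilon}\Big)^{\frac2{1+3\nu}},\qquad H(\lambda)=\sum_{i=1}^d\log_+\frac{\lambda_i}{\lambda},\qquad \mathcal N=\inf_{\lambda>0}\{Q(\lambda)+H(\lambda)\}.$$

Here $Q(\lambda)$ is the classical optimal complexity at curvature level $\lambda$. The term $H(\lambda)$ charges a logarithm for each eigenvalue above that level.

**Theorem 1.** The following hold for all $d,A,\nu,R,\varepsilon$.

**(a)** The deterministic method of Section 2, whose only input is a number $r>0$, satisfies $f(x_T)-f^*\le\varepsilon$ for every $f\in\mathcal F(A,\nu,R)$ with $R\ge r$ and every

$$T\ge C\big(1+\mathcal N+\log(R/r)\big).$$

It computes $x_T$ from $T+1$ subgradients.

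**(b)** Suppose a deterministic method finds an $\varepsilon$-minimizer of every $f\in\mathcal F(A,\nu,R)$ using at most $T$ calls to a value-and-subgradient oracle. Then $T+1\ge\mathcal N/C$, even if the method knows $A,\nu,R,\varepsilon$.

Thus the oracle complexity is $\Theta(1+\mathcal N)$, counting the output as one call. Knowing $A$, $\nu$ and $\varepsilon$ saves at most a constant factor.

Part (a) follows from a statement that also allows constraints and mixtures of smoothness types. Call a convex $f:\mathbb R^d\to\mathbb R$ *$(A,\delta)$-smooth* if

$$f(y)-f(x)-\langle g,y-x\rangle\le\tfrac12\|y-x\|_A^2+\delta\qquad\text{for all }x,y\text{ and }g\in\partial f(x).\tag{2}$$

**Theorem 2.** Let $X\ni0$ be a known closed convex set. Let $f$ be $(A,\delta)$-smooth, let $x^*$ minimize $f$ on $X$, and let $R\ge\max\{r,\|x^*\|\}$. Let $g_0$ be the subgradient returned at $0$, and put $\Lambda=\log(2+R\|g_0\|/\varepsilon)$. The iterates of the method lie in $X$. For every $\lambda>0$, they satisfy $f(x_T)-f(x^*)\le\varepsilon$ whenever

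$$T\ge C\Big(R\sqrt{\frac\lambda\varepsilon}+\frac{\lambda\delta R^2}{\varepsilon^2}+H(\lambda)+\log\frac Rr+\Lambda\Big).\tag{3}$$

### 1.2 Consequences

The same method has all the following guarantees on unconstrained problems. We omit the additive $O(1+\log(R/r))$ iterations. The derivations are in Section 7.

**(A) Dimension-free rates beyond acceleration.** For every Schatten norm $\|A\|_p$ with $p\ge1$,

$$f(x_T)-f^*\le C\,\big(R\sqrt{\|A\|_p}\big)^{1+\nu}\;T^{-\frac{1+3\nu}2-\frac{1+\nu}{2p}},$$

and this rate is optimal. For example, let $f(x)=\frac1n\sum_i\varphi_i(\langle w_i,x\rangle)$ with convex $\varphi_i$ and $\|w_i\|\le1$. The error is $O(R^2/T^3)$ for 1-smooth losses such as the logistic loss. It is $O(R/T)$ for 1-Lipschitz losses such as the hinge loss. The method sees only subgradients of $f$, never the data. The standard black-box guarantees are $O(R^2/T^2)$ and $O(R/\sqrt T)$.

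**(B) Acceleration survives low-dimensional nonsmoothness.** Let $f$ be the sum of an $L$-smooth convex function and an $L_0$-Lipschitz convex function that depends on only $n$ unknown directions. Then $O\big(\sqrt{LR^2/\varepsilon}+n\log(2+L_0R/\varepsilon)\big)$ subgradients of the sum suffice.

**(C) The classical classes in every dimension.** If the right side of (1) is $L\|y-x\|^{1+\nu}$, put $Q_0=(LR^{1+\nu}/\varepsilon)^{2/(1+3\nu)}$. The complexity is then

$$\Theta\big(1+d\log(1+Q_0/d)\big).$$

This describes the whole transition from accelerated methods to cutting-plane methods. The better of those two gives $O(\min\{Q_0,\,d\log(2+Q_0)\})$, which is larger by an unbounded factor when, for example, $Q_0=d\log d$.

### 1.3 Previous work

The isotropic complexity is $\Theta(Q_0)$ in high dimension and $\Theta(d\log(1/\varepsilon))$ as $\varepsilon\to0$ [2, 3]. The methods of [4, 5] attain $O(Q_0)$ without knowing $L$ or $\nu$, and [1] does so without line search. Jiang, Tang and Zhang [6] also dispense with $\varepsilon$ and adapt to unknown growth conditions. These guarantees depend on $A$ only through $\lambda_1$.

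For a quadratic with Hessian $A$, conjugate gradients needs $O(1+\sqrt{\lambda R^2/\varepsilon}+\#\{i:\lambda_i>\lambda\})$ steps for every $\lambda$ (cf. [7]). Theorem 1 shows that passing to general convex functions costs exactly the logarithmic weights in $H$.

Liu, Zhao, Xu, Yue and Fang [8] obtain spectrum-adaptive rates for non-quadratic functions with a Lipschitz Hessian. Under a trace bound their complexity is $\tilde O(\varepsilon^{-3/7})$, while ours is $O(\varepsilon^{-1/3})$. The assumptions differ: they bound the trace at each point, whereas we assume one dominating matrix and no Hessian regularity.

Martínez-Rubio and Guzmán [9] and Martínez-Rubio, Bullins, Guzmán and Molina [10] resolve, up to logarithmic factors, the related problem of known mismatched $\ell_p/\ell_q$ geometries. The paper [11] adapts a cutting-plane method to exact or approximate low-dimensional structure in the gradients. Bubeck and Lee [13] combine centers of localization sets with first-order methods.

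To my knowledge, both the complexity formula in Theorem 1 and its attainability without knowledge of $A$ are new.

The proof borrows several ideas:

- The method is a regularized, homogeneous relative of the method of inscribed ellipsoids, and Lemma 3 follows the idea behind that method's volume inequality [12].
- The form of the subproblem appears in confidence-weighted learning [14].
- Null steps and aggregation come from bundle methods [15].
- Condition (2) is a matrix version of the inexact smoothness in [5, 16]. As in [1], we use it only through cocoercivity.
- The lower bound combines a bisection adversary [2] with local smoothing [17].

## 2. The method

Let $g(x)\in\partial f(x)$ be the oracle's answer at $x$, and let $f^*=f(x^*)$.

Lift each $u\in\mathbb R^d$ to $\hat u=(1,u/r)\in\mathbb R^{d+1}$. Identify an affine function $a$ with the vector $(a(0),r\nabla a)$, so that $a(u)=\langle a,\hat u\rangle$. The constant function one is $\mathbf 1=(1,0)$.

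The method keeps a list $\mathcal L$ of pairs $(a,\rho)$, where $a$ is affine and $\rho\in\{\frac12,1\}$. The list defines the program

$$\begin{aligned}P(\mathcal L):\quad\text{minimize}\quad&\Phi(m,\Sigma)=\|m\|^2+\operatorname{tr}\Sigma-\log\det\Sigma-(d+1)\\ \text{subject to}\quad&\Sigma\succ0,\qquad m\in\{s\hat z:s>0,\ z\in X\},\\&\langle a,m\rangle\ge\rho\|a\|_\Sigma\quad\text{for all }(a,\rho)\in\mathcal L.\end{aligned}$$

The last constraint says that the ellipsoid with center $m$ and shape matrix $\rho^2\Sigma$ lies in the half-space $\langle a,\cdot\rangle\ge0$. The objective is twice the relative entropy of $N(m,\Sigma)$ from the standard Gaussian. The program is convex in $(m,\Sigma^{1/2})$.

Call $(m,\Sigma)$ *good* if it is feasible and its value is within $1/100$ of the infimum. Call the point $z\in X$ with $m=s\hat z$ its *center*. Every affine $a$ satisfies $a(z)=\langle a,m\rangle/\langle\mathbf 1,m\rangle$.

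**Initialization.** Let $g_0=g(0)$. If $g_0=0$, then $x_0$ is optimal and we stop. Otherwise set

$$\alpha_0=\tfrac19,\qquad a_0(u)=r\|g_0\|-\langle g_0,u\rangle,\qquad\mathcal L=\{(\mathbf 1,1),(a_0,\tfrac12)\},$$

and $m_0=(1/\sqrt2,0)$, $\Sigma_0=\operatorname{diag}(\frac12,I)$.

**Iteration $t=0,1,\dots$** Let $z_t$ be the center of $(m_t,\Sigma_t)$. Put $\kappa_t=a_t(z_t)$ and $\xi_t=\alpha_t\kappa_t$.

1. Query $y_t=x_t+\alpha_t(z_t-x_t)$, and form the relaxed cut
$$b_t(u)=\xi_t+\langle g(y_t),y_t-u\rangle.$$
2. Aggregate it with $a_t$:
$$\theta_t=\frac{\kappa_t}{\kappa_t+\max\{0,-b_t(z_t)\}},\qquad c_t=(1-\theta_t)a_t+\theta_tb_t.$$
3. If $\langle c_t,m_t\rangle\ge\frac12\|c_t\|_{\Sigma_t}$, take a **serious step**. Add $(c_t,\frac12)$ to $\mathcal L$, keep the pair $(m_t,\Sigma_t)$, and set
$$x_{t+1}=y_t,\qquad a_{t+1}=b_t,\qquad\alpha_{t+1}=\min\{2\alpha_t,\tfrac19\}.$$
4. Otherwise take a **null step**. Add $(c_t,1)$ to $\mathcal L$, compute a good pair $(m_{t+1},\Sigma_{t+1})$, and set
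$$x_{t+1}=x_t,\qquad a_{t+1}=a_t,\qquad\alpha_{t+1}=\tfrac12\alpha_t\min\{1,\kappa_t/\kappa_{t+1}\}.$$

Write $\Phi_t=\Phi(m_t,\Sigma_t)$. The method maintains three invariants:

- The current pair is good.
- Every listed function is positive at $x^*$.
- The function $a_t$ is listed, and $a_t(u)=a_t(x_t)+\langle g(x_t),x_t-u\rangle$ with $a_t(x_t)>0$.

The initial pair is feasible and has $\Phi_0=\log2$. It is also optimal: for any feasible pair, with $s=\|\mathbf 1\|_\Sigma^2$, Hadamard's inequality gives $\Phi\ge2s-\log s-1\ge\log2$. The other two invariants hold initially by the definition of $a_0$ and convexity.

Suppose the invariants hold at time $t$. Then $\kappa_t>0$ and $b_t(x^*)\ge\xi_t>0$, so $c_t(x^*)>0$. The new program is therefore feasible, since it contains $(s\hat x^*,I)$ for large $s$. If $b_t(z_t)<0$, then $c_t(z_t)=0$ and the step is null. Hence $c_t=b_t$ in every serious step. A serious step adds a constraint that the current pair satisfies, so that pair stays good. The invariants thus hold at time $t+1$.

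**Plan of the proof.** Sections 3 and 4 show that $\Phi_t$ grows linearly in $t$, using convexity alone. Section 5 shows that, while the error exceeds $\varepsilon$, the normalized gradients of the cuts form a short path. A short path yields a feasible pair with small $\Phi$. The matrix $A$ is used only to construct this comparison pair, which is why the method never needs to know it.

## 3. Null steps increase the potential

**Lemma 3.** Let $(m,\Sigma)$ and $(m',\Sigma')$ be feasible for $P(\mathcal L)$, and suppose the average of their values exceeds the infimum by $\gamma$. For $c\ne0$, put $\sigma=\|c\|_\Sigma$ and $\sigma'=\|c\|_{\Sigma'}$. Then

$$\max\big\{\langle c,m-m'\rangle^2,\ (\sigma-\sigma')^2\big\}\le4(e^\gamma-1)\,\sigma\sigma'.$$

*Proof.* By simultaneous diagonalization, write $\Sigma=UU^\top$ and $\Sigma'=UD^2U^\top$ with $D$ positive and diagonal. Put

$$\bar m=\tfrac12(m+m'),\qquad v=\tfrac12(m-m'),\qquad G=UDU^\top.$$

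Then $G\preceq\frac12(\Sigma+\Sigma')$ and $\log\det G=\frac12(\log\det\Sigma+\log\det\Sigma')$. By Cauchy–Schwarz, $\|a\|_G^2\le\|a\|_\Sigma\|a\|_{\Sigma'}$ for every $a$.

For $(a,\rho)\in\mathcal L$, we have $\langle a,\bar m\rangle\ge0$ and

$$\langle a,\bar m\rangle^2=\langle a,m\rangle\langle a,m'\rangle+\langle a,v\rangle^2\ge\rho^2\|a\|^2_{G+vv^\top}.$$

So $(\bar m,G+vv^\top)$ is feasible. Since $\|\bar m\|^2+\|v\|^2=\frac12(\|m\|^2+\|m'\|^2)$, its value is at most the average value minus $\log(1+v^\top G^{-1}v)$. Hence $v^\top G^{-1}v\le e^\gamma-1$, and

$$\langle c,m-m'\rangle^2\le4\,(v^\top G^{-1}v)\,\|c\|_G^2\le4(e^\gamma-1)\sigma\sigma'.$$

Next, let $\bar\Sigma=U(\frac{I+D}2)^2U^\top$. The pair $(\bar m,\bar\Sigma)$ is feasible by the triangle inequality, and $\bar\Sigma\preceq\frac12(\Sigma+\Sigma')$. Its value is therefore at most the average value minus $\sum_i\log\psi(D_{ii})$, where $\psi(s)=(1+s)^2/(4s)\ge1$. Thus $\psi(D_{ii})\le e^\gamma$ for every $i$.

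The ratio $\sigma'/\sigma$ lies between the smallest and largest $D_{ii}$, and $\psi$ is convex. So $\psi(\sigma'/\sigma)\le e^\gamma$, which is the second inequality. ∎

**Lemma 4.** In a null step, $\Delta=\Phi_{t+1}-\Phi_t$ satisfies $\Delta\ge\frac1{50}$ and $\log(\kappa_{t+1}/\kappa_t)\le280\Delta$.

*Proof.* The old and new pairs are both feasible for the old list. Lemma 3 applies to them with $\gamma\le\Delta/2+1/100$.

Take $c=c_t$ and $s=\sigma'/\sigma$. We have $\langle c,m_t\rangle\le\sigma/2$ and $\langle c,m_{t+1}\rangle\ge\sigma'$. There are two cases.

- If $s\ge\frac34$, then $e^\gamma-1\ge(s-\frac12)^2/(4s)\ge\frac1{48}$.
- If $s\le\frac34$, then $e^\gamma-1\ge(1-s)^2/(4s)\ge\frac1{48}$.

So $\gamma\ge\frac1{49}$. It follows that $\Delta\ge\frac1{50}$ and $\gamma\le\Delta$.

For a function $a$ in the old list, put $p=\langle a,m_t\rangle$ and $p'=\langle a,m_{t+1}\rangle$. Feasibility and Lemma 3 give $(p-p')^2\le16(e^\gamma-1)pp'$. Hence both $p/p'$ and $p'/p$ are at most $16e^\gamma$. Applying this to $a_t$ and to $\mathbf 1$ gives

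$$\log(\kappa_{t+1}/\kappa_t)\le\log256+2\Delta\le280\Delta.\qquad∎$$

## 4. Descent and the number of serious steps

Define

$$\Gamma_t=f(x_t)-f^*+\xi_t/4>0.$$

**Lemma 5.** For every $t$:

1. In a serious step, $\kappa_{t+1}\le\kappa_t-\frac89a_t(x_t)$.
2. $\Gamma_t-\Gamma_{t+1}\ge\xi_t/8$.
3. Both $a_t(x^*)$ and $c_t(x^*)$ are at least $\frac45\Gamma_t$.
4. $0\le\theta_t\langle g(y_t)-g(x_t),y_t-x_t\rangle\le\frac98\xi_t$.

*Proof.* Drop the index $t$, and use primes for the index $t+1$. Put $p=\langle g(y),x-z\rangle$. The definitions and monotonicity of subgradients give

$$b(z)=\xi+(1-\alpha)p,\qquad0\le\langle g(y)-g(x),y-x\rangle=\alpha\big(\kappa-a(x)-p\big).\tag{4}$$

*Part 1.* In a serious step,

$$\kappa'=b(z)\le\alpha\kappa+(1-\alpha)(\kappa-a(x))\le\kappa-\tfrac89a(x).$$

*Part 2.* In a null step, $x'=x$ and $\xi'\le\xi/2$, which gives the claim. In a serious step, $\xi'\le2\alpha\kappa'$, so

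$$f(x)-f(y)\ge\alpha p=\frac{\alpha}{1-\alpha}(\kappa'-\xi)\ge\frac{\xi'}2-\frac\xi8.$$

Therefore $\Gamma-\Gamma'\ge\xi'/4+\xi/8$.

*Part 3.* By convexity, $f(y)\ge f(x)-\alpha(\kappa-a(x))\ge f(x)-\xi$. Also $f(y)\ge f^*$, because $y\in X$. Hence

$$b(x^*)\ge\xi+f(y)-f^*\ge\max\{\xi,\ f(x)-f^*\}\ge\tfrac45\Gamma.$$

Moreover $a_0(x^*)\ge r\|g_0\|+f(0)-f^*\ge\Gamma_0$. Each $a_t$ is either $a_0$ or an earlier $b_s$, and $\Gamma$ is decreasing. This proves the claim for $a_t$, and hence for the convex combination $c_t$.

*Part 4.* By (4), $\kappa-p=(\kappa-b(z))/(1-\alpha)$. By definition, $\theta(\kappa-b(z))\le\kappa$. Thus

$$\theta\langle g(y)-g(x),y-x\rangle\le\theta\alpha(\kappa-p)\le\frac{\xi}{1-\alpha}\le\tfrac98\xi.\qquad∎$$

The next lemma is what makes a line search unnecessary.

**Lemma 6.** If $\Gamma_T\ge\varepsilon$, then $T\le C(\Phi_T+\Lambda)$.

*Proof.* Let $n$ be the number of null steps among the first $T$ steps. Let $J$ be the sum of $\log_+(\kappa_{t+1}/\kappa_t)$ over those steps. Lemma 4 gives $n\le50\Phi_T$ and $J\le280\Phi_T$.

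Call a serious step *short* if $\alpha_t\le\frac1{18}$, and *long* otherwise. Short steps double $\alpha$, and long steps do not decrease it. Null steps decrease $\log\alpha$ by $n\log2+J$ in total. Since $\alpha_T\le\alpha_0$, there are at most $n+J/\log2$ short steps.

All but at most $n+1$ long steps $t$ are followed by a serious step $t+1<T$. For such $t$,

$$a_{t+1}(x_{t+1})=\xi_t\ge\kappa_t/18\ge\kappa_{t+1}/18.$$

Lemma 5(1) then gives $\kappa_{t+2}\le(1-\frac4{81})\kappa_{t+1}$. Serious steps never increase $\kappa$, so there are at most $\frac{81}4\big(J+\log(\kappa_0/\kappa_T)\big)$ such $t$.

It remains to bound $\kappa_T$ from below. The value $\Phi_T$ is the sum of $\|m_T\|^2$ and the nonnegative terms $s-1-\log s$ over the eigenvalues $s$ of $\Sigma_T$. Hence $\|m_T\|^2\le\Phi_T$ and $\Sigma_T\succeq e^{-\Phi_T-1}I$. Since $\|\hat x^*\|\le\sqrt2R/r$, Lemma 5(3) gives

$$\|a_T\|\ge\frac{a_T(x^*)}{\|\hat x^*\|}\ge\frac{\varepsilon r}{2R}.$$

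Consequently,

$$\kappa_T\ge\frac{\|a_T\|_{\Sigma_T}}{2\|m_T\|}\ge\frac{\varepsilon r\,e^{-(\Phi_T+1)/2}}{4R\sqrt{\Phi_T}}.$$

As $\kappa_0=r\|g_0\|$ and $\Lambda\ge\log2$, we obtain $\log(\kappa_0/\kappa_T)\le C(\Phi_T+\Lambda)$. Adding the counts proves the lemma. ∎

## 5. A comparison ellipsoid and the upper bounds

We first show that a short path fits inside an ellipsoid of small volume, in any dimension.

**Lemma 7.** Let $M_0\succ0$ and $v_0=0$. Suppose $v_i=\mu_i(v_{i-1}+w_i)$ with $\mu_i\ge1$ for $i=1,\dots,n$. Then there is $M\succeq M_0$ such that $\|v_i\|_{M^{-1}}\le3$ for all $i$, and

$$\log\frac{\det M}{\det M_0}\le4\sum_{i=1}^n\ell_i,\qquad\text{where }\ \ell_i=\log\mu_i+\log\big(1+\|w_i\|_{M_0^{-1}}\big).$$

*Proof.* Start with $M=M_0$ and process the indices in order. Whenever $\|v_i\|_{M^{-1}}>3$, replace $M$ by $M+v_iv_i^\top$. This makes $\|v_i\|_{M^{-1}}<1$. Since $M$ only increases, all the required norm bounds hold at the end.

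Consider an update at index $i$. Let $j$ be the index of the previous update, or $0$ if there is none, and put $\ell=\ell_{j+1}+\dots+\ell_i$. Let $|\cdot|$ be the $M^{-1}$-norm just before the update. Then $|v_j|\le1$, and $1+|v_k|\le e^{\ell_k}(1+|v_{k-1}|)$ for each $k$. Hence

$$4<1+|v_i|\le2e^\ell.$$

This forces $e^\ell>2$, so $1+|v_i|\le e^{2\ell}$. The update therefore increases $\log\det M$ by $\log(1+|v_i|^2)\le4\ell$. The index intervals belonging to different updates are disjoint, so summing proves the lemma. ∎

**Lemma 8.** Let $f$ be $(A,\delta)$-smooth, and suppose $\Gamma_T\ge\varepsilon$. For all $\lambda>0$ and $0<\beta\le R$,

$$\Phi_T\le C\Big(H(\lambda)+\log\frac Rr+\Lambda+\frac{R^2}{\beta^2}+\beta\sqrt{\frac{\lambda T}\varepsilon}+\frac{\beta T\sqrt{\lambda\delta}}\varepsilon\Big).$$

*Proof.* Let $B$ have the eigenvectors of $A$ and the eigenvalues $\max\{\lambda_i,\lambda\}$. Put $M_0=B/\lambda$. Then $B\succeq A$, $M_0\succeq I$ and $\log\det M_0=H(\lambda)$.

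*Step 1: consecutive cuts have close gradients.* By convexity and (2), every $w$ satisfies

$$f(x)+\langle g(x),w-x\rangle\le f(y)+\langle g(y),w-y\rangle+\tfrac12\|w-y\|_B^2+\delta.$$

Take $w=y+B^{-1}(g(x)-g(y))$. Adding the resulting inequality to its counterpart with $x$ and $y$ exchanged gives

$$\|g(x)-g(y)\|_{B^{-1}}^2\le\langle g(x)-g(y),x-y\rangle+2\delta.$$

Put $c_{-1}=a_0$, and $q_t=-\nabla c_t$ for $t\ge-1$. For $t\ge0$ we have $q_t-g(x_t)=\theta_t(g(y_t)-g(x_t))$ with $0<\theta_t\le1$. Lemma 5(4) therefore gives

$$\|q_t-g(x_t)\|_{B^{-1}}\le\omega_t:=\sqrt{2(\xi_t+\delta)}.$$

If $t=0$ or step $t-1$ was serious, then $q_{t-1}=g(x_t)$. Otherwise $x_t=x_{t-1}$. With $\omega_{-1}=0$, in all cases

$$\|q_t-q_{t-1}\|_{M_0^{-1}}\le\sqrt\lambda\,(\omega_t+\omega_{t-1}).\tag{5}$$

*Step 2: the normalized path is short.* By Lemma 5(2),

$$\sum_{t=0}^{T-1}\frac{\xi_t}{\Gamma_t^2}\le8\sum_{t=0}^{T-1}\Big(\frac1{\Gamma_{t+1}}-\frac1{\Gamma_t}\Big)\le\frac8\varepsilon.$$

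Cauchy–Schwarz then gives

$$\Omega:=\sum_{t=0}^{T-1}\frac{\omega_t}{\Gamma_t}\le4\sqrt{\frac T\varepsilon}+\frac{T\sqrt{2\delta}}\varepsilon.\tag{6}$$

Put $\Gamma_{-1}=\Gamma_0$, and apply Lemma 7 to the vectors $\beta q_t/\Gamma_t$ for $t=-1,\dots,T-1$. The first vector has multiplier $1$ and increment $\beta g_0/\Gamma_0$. The others have multiplier $\Gamma_{t-1}/\Gamma_t\ge1$ and increment $\beta(q_t-q_{t-1})/\Gamma_{t-1}$.

The product of the multipliers is at most $\Gamma_0/\varepsilon$. By (5), the $M_0^{-1}$-norms of the increments after the first sum to at most $2\beta\sqrt\lambda\,\Omega$. We obtain $M\succeq I$ with

$$\|q_t\|_{M^{-1}}\le\frac{3\Gamma_t}\beta\le\frac{4c_t(x^*)}\beta\qquad(-1\le t<T),\tag{7}$$

where the second inequality is Lemma 5(3), and with

$$\log\det M\le H(\lambda)+4\log\frac{\Gamma_0+\beta\|g_0\|}\varepsilon+8\beta\sqrt\lambda\,\Omega.\tag{8}$$

Since $\Gamma_0\le2R\|g_0\|$ and $\beta\le R$, the middle term is at most $C\Lambda$.

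*Step 3: a feasible pair.* Put $\eta=1/\|\hat x^*\|\ge r/(\sqrt2R)$ and $s=\sqrt{\eta^2+16r^2/\beta^2}$. Define

$$m^*=s\hat x^*,\qquad\Sigma^*=\eta^2\hat x^*(\hat x^*)^\top+\operatorname{diag}(0,M^{-1}).$$

We have $\|\mathbf 1\|_{\Sigma^*}=\eta\le s=\langle\mathbf 1,m^*\rangle$. By (7),

$$\|c_t\|_{\Sigma^*}^2=\eta^2c_t(x^*)^2+r^2\|q_t\|_{M^{-1}}^2\le s^2c_t(x^*)^2=\langle c_t,m^*\rangle^2,$$

and $\langle c_t,m^*\rangle>0$. So $(m^*,\Sigma^*)$ is feasible for the list at time $T$.

Finally, $\|m^*\|^2\le1+32R^2/\beta^2$ and $\operatorname{tr}\Sigma^*\le d+1$. A Schur complement gives $\det\Sigma^*=\eta^2/\det M$. Since the method's pair is good,

$$\Phi_T\le\frac1{100}+1+\frac{32R^2}{\beta^2}+\log\frac{2R^2}{r^2}+\log\det M.$$

Inserting (6) and (8) completes the proof. ∎

**Proof of Theorem 2.** All iterates are convex combinations of points of $X$. Suppose $f(x_T)-f^*>\varepsilon$, so that $\Gamma_T\ge\varepsilon$. By Lemmas 6 and 8, there is a universal $C_1$ such that for all $0<\beta\le R$,

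$$T\le C_1\Big(H(\lambda)+\log\frac Rr+\Lambda+\frac{R^2}{\beta^2}+\beta\sqrt{\frac{\lambda T}\varepsilon}+\frac{\beta T\sqrt{\lambda\delta}}\varepsilon\Big).$$

Since $\Lambda\ge\log2$, condition (3) with a large enough constant implies $T\ge2C_1$. We may therefore take $\beta^2=2C_1R^2/T$. The term $C_1R^2/\beta^2$ equals $T/2$, and moving it to the left gives

$$T\le C\Big(H(\lambda)+\log\frac Rr+\Lambda+R\sqrt{\frac\lambda\varepsilon}+\sqrt T\,\frac{R\sqrt{\lambda\delta}}\varepsilon\Big).$$

By Young's inequality, the last term contributes at most $T/2+C\lambda\delta R^2/\varepsilon^2$. This contradicts (3) when the constant there is large enough. ∎

**Proof of Theorem 1(a).** Fix $\lambda>0$. Put $Q=Q(\lambda)$, $\delta=\varepsilon/Q$ and $\tau=\delta^{1/(1+\nu)}$. Considering $s\le\tau$ and $s\ge\tau$ separately shows that $s^{1+\nu}\le\tau^{\nu-1}s^2+\delta$ for all $s\ge0$. So $f$ is $(2\tau^{\nu-1}A,\delta)$-smooth.

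Apply Theorem 2 with the threshold $\lambda'=2\tau^{\nu-1}\lambda$. The spectral term is still $H(\lambda)$. The definition of $Q$ gives $\lambda R^2=\tau^2Q^3$, so

$$\lambda'R^2/\varepsilon=2Q^2,\qquad\lambda'\delta R^2/\varepsilon^2=2Q.$$

It remains to bound $\Lambda$. Put $w=Rg_0/\|g_0\|$, and use (1) at $x^*$ with $0\in\partial f(x^*)$:

$$R\|g_0\|\le f(w)-f^*\le(2R\sqrt{\lambda_1})^{1+\nu}\le4\varepsilon\,Q^{\frac{1+3\nu}2}(\lambda_1/\lambda)^{\frac{1+\nu}2}.\tag{9}$$

Hence $\Lambda\le C(1+Q+H(\lambda))$. The method does not depend on $\lambda$, so we may take the infimum over $\lambda$. ∎

## 6. The lower bound

We prove Theorem 1(b). Put $N=T+1$ and regard the output as the $N$-th query. Choose $\lambda$ so that $Q(\lambda)=2^{14}N$. We show that the method fails on some $f\in\mathcal F(A,\nu,R)$ if $H(\lambda)\ge5N$. It follows that every successful method has $\mathcal N\le(2^{14}+5)N$.

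Assume $H(\lambda)\ge5N$. Work in an eigenbasis of $A$, write $w=A^{1/2}x$, and put

$$h=\frac R2\sqrt{\frac\lambda N},\qquad\chi=\frac h{8N},\qquad W_i=R\sqrt{\frac{\lambda_i}N}.$$

**Interval trees.** Give coordinate $i$ the depth

$$k_i=\begin{cases}1+\lfloor\log_{64}(\lambda_i/\lambda)\rfloor&\text{if }\lambda_i\ge\lambda,\\0&\text{otherwise.}\end{cases}$$

Then $\sum_ik_i\ge H(\lambda)/5\ge N$. Also $4W_i8^{-l}\ge h$ whenever $1\le l\le k_i$.

The root interval of coordinate $i$, at level $0$, is $[-W_i,W_i]$. The two children of an interval are its leftmost and rightmost quarters. To an interval $I$ at level $l\ge1$ of coordinate $i$, associate the function

$$V(w)=2^{1-l}\operatorname{dist}(w_i,I),$$

which is convex and 1-Lipschitz.

**The adversary.** It keeps a current interval for each coordinate, starting from the roots. Let $w^t$ be the $t$-th query, in the $w$ coordinates. The adversary considers both children of every current interval whose level is below its depth $k_i$. Among these it selects the child whose function is largest at $w^t$. It calls that function $V_t$ and makes the child current. This is possible for all $t\le N$, because $\sum_ik_i\ge N$.

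We claim that

$$V_t(w^t)\ge h,\qquad V_s(w^t)\le V_t(w^t)\quad\text{for all }s>t.\tag{10}$$

Consider a coordinate $i$ that is still available at time $t$. Let its current interval have midpoint $o$, and let its children have level $l$ and length $\ell=2W_i4^{-l}$. The child farther from $w_i^t$ has value

$$2^{1-l}(|w_i^t-o|+\ell)\ge4W_i8^{-l}\ge h.$$

Every deeper descendant has value at most $2^{-l}(|w_i^t-o|+2\ell)$, which is no larger. Each later $V_s$ belongs to a child or deeper descendant in some such coordinate. The maximality of $V_t$ now gives (10).

**Smoothing.** Define

$$F_t=\max_{1\le s\le t}(V_s-3\chi s),\qquad E_t(w)=\min_v\Big\{F_t(v)+\frac{\|v-w\|^2}{2\chi}\Big\},\qquad f_t(x)=\frac{\chi^\nu}2E_t(A^{1/2}x).$$

The adversary answers the $t$-th query using $f_t$. Since $F_t$ is convex and 1-Lipschitz, its Moreau envelope $E_t$ has the following standard properties:

- It is convex and 1-Lipschitz, and its gradient is $1/\chi$-Lipschitz.
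- It satisfies $F_t-\chi/2\le E_t\le F_t$.
- The minimizing $v$ lies within distance $\chi$ of $w$.

By (10) and the offsets $3\chi s$, we have $F_N=F_t$ on the ball of radius $3\chi/2$ around $w^t$. Hence $E_N=E_t$ on the ball of radius $\chi/2$. All answers are therefore consistent with $f=f_N$.

**Membership in the class.** With $D=\|w'-w\|$,

$$E_N(w')-E_N(w)-\langle\nabla E_N(w),w'-w\rangle\le\min\Big\{2D,\frac{D^2}{2\chi}\Big\}\le\frac{2D^{1+\nu}}{\chi^\nu}.$$

So $f$ satisfies (1).

For each coordinate that was ever selected, choose $w_i^*$ in its final interval and put $x_i^*=w_i^*/\sqrt{\lambda_i}$. Set all other coordinates of $w^*$ and $x^*$ to zero. At most $N$ coordinates were selected, and each has $|x_i^*|\le R/\sqrt N$. Thus $\|x^*\|\le R$.

Every $V_s$ vanishes at $w^*$, so $F_N(w^*)=-3\chi=\min F_N$. Consequently $x^*$ minimizes $f$, and $f^*<0$. In particular, $f\in\mathcal F(A,\nu,R)$.

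**The error.** By (10), $E_N(w^N)\ge h-3\chi N-\chi/2>h/2$. The error of the output therefore exceeds

$$\frac{\chi^\nu h}4\ge\frac{h^{1+\nu}}{32N^\nu}\ge\frac{(R\sqrt\lambda)^{1+\nu}}{128\,N^{(1+3\nu)/2}}=\frac\varepsilon{128}\Big(\frac{Q(\lambda)}N\Big)^{\frac{1+3\nu}2}\ge\varepsilon.\qquad∎$$

## 7. Derivation of the consequences

**(C)** Substituting $q=Q(\lambda)$ gives

$$\mathcal N=\inf_{q>0}\{q+d'\log_+(Q_0/q)\},\qquad d'=\tfrac{1+3\nu}{1+\nu}\,d\in[d,2d].$$

The minimizer is $q=\min\{Q_0,d'\}$, so $\mathcal N=\Theta(d\log(1+Q_0/d))$.

**(A)** We have $H(\lambda)\le(\|A\|_p/\lambda)^p$. Let $C$ be the constant of Theorem 1(a). Choose $\lambda$ so that this bound equals $T/(3C)$, and then choose $\varepsilon$ so that $Q(\lambda)=T/(3C)$. This gives the stated rate. For optimality, let $A$ be a multiple of the identity in a dimension $d$ that is a large constant times $T$, and apply (C) with $Q_0=d$.

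In the example, put $S=\frac1n\sum_iw_iw_i^\top$, so that $\operatorname{tr}S\le1$. Condition (1) holds with $(A,\nu)=(S/2,1)$ for 1-smooth losses, and with $(A,\nu)=(4S,0)$ for 1-Lipschitz losses.

**(B)** Let $\Pi$ be the orthogonal projection onto the span of the $n$ directions. Increase $L$ if necessary so that $q=\sqrt{LR^2/\varepsilon}\ge1$, and put $\delta=\varepsilon/q$. With $u=y-x$, the left side of (2) is at most

$$\tfrac L2\|u\|^2+2L_0\|\Pi u\|\le\tfrac L2\|u\|^2+\tfrac{L_0^2}\delta\|\Pi u\|^2+\delta.$$

Apply Theorem 2 with $A=LI+(2L_0^2/\delta)\Pi$ and $\lambda=L$. The first two terms of (3) both equal $q$, and $H(L)\le n\log(1+2L_0^2R^2/\varepsilon^2)$. As in (9), $R\|g_0\|\le2LR^2+4L_0R$, so $\Lambda$ is absorbed by the other terms.

## 8. Computation and scope

**Arithmetic cost.** Let $X=\mathbb R^d$, and let $V$ be the span of the listed vectors. At iteration $t$, its dimension is at most $t+3$. Project $m$ onto $V$, and replace $\Sigma$ by its compression to $V$ together with the identity on $V^\perp$. This preserves the constraints. By Fischer's determinant inequality, it does not increase $\Phi$.

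After $O(dt)$ work to update an orthonormal basis of $V$, a null step is therefore a convex program in $O(t^2)$ variables. With $\Sigma=S^2$, it minimizes $\|m\|^2+\|S\|_F^2-2\log\det S$ subject to $\langle a,m\rangle\ge\rho\|Sa\|$. Only a fixed absolute accuracy is required.

This program is well bounded. If the optimal value of $\Phi$ is at most $K\ge1$, an optimal pair has $\|m\|,\|S\|=O(\sqrt K)$ and $S\succeq e^{-K}I$. A ball of radius $e^{-O(K)}$ around $(2m,S)$ is then feasible, with objective value $O(K+t)$. So the ellipsoid method finds a good pair in $\operatorname{poly}(t,K)$ real-arithmetic operations, and $K$ can be found by doubling.

Let $N$ be the right side of (3). Lemma 8, with $\beta=R/\sqrt N$, gives $K=O(N)$ until an $\varepsilon$-solution is reached. The total arithmetic cost is thus $O(dN^2)+\operatorname{poly}(N)$.

**Composite problems.** Suppose we minimize $f+h$ over $X$, where $h$ is known, convex and $L_h$-Lipschitz. Apply Theorem 2 to $f(x)+L_hv$ on the set $\{(x,v):x\in X,\ h(x)-h(0)\le L_hv\}$. This appends a zero eigenvalue to $A$, multiplies $R$ by at most $\sqrt2$, and adds at most $L_h$ to $\|g_0\|$ inside $\Lambda$.

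**Limitations.** The lower bound is for deterministic methods, and the additive term $\log(R/r)$ is not claimed to be optimal. Adaptation to growth conditions, as in [6], is not treated. The method stores all its cuts, and its iterations cost far more than those of [1]. It remains open whether the complexity $\mathcal N$ can be attained with a constant number of rank-one matrix updates per iteration.

## References

1. T. Li and G. Lan. A simple uniformly optimal method without line search for convex optimization. arXiv:2310.10082.
2. A. Nemirovski and D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.
3. A. Nemirovskii and Yu. Nesterov. Optimal methods of smooth convex minimization. *USSR Comput. Math. Math. Phys.* 25, 1985.
4. G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. *Math. Program.* 149, 2015.
5. Yu. Nesterov. Universal gradient methods for convex optimization problems. *Math. Program.* 152, 2015.
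6. L. Jiang, K. Tang and Z. Zhang. Optimal parameter-free first-order methods for convex optimization with unknown growth and smoothness. arXiv:2607.11878.
7. O. Axelsson and G. Lindskog. On the rate of convergence of the preconditioned conjugate gradient method. *Numer. Math.* 48, 1986.
8. Y. Liu, H. Zhao, Y. Xu, P. Yue and C. Fang. Accelerated gradient algorithms with adaptive subspace search for instance-faster optimization. arXiv:2312.03218.
9. D. Martínez-Rubio and C. Guzmán. Stable movement for nondual Lipschitz convex optimization: efficiency and nearly optimal oracle rates. arXiv:2609.20701.
10. D. Martínez-Rubio, B. Bullins, C. Guzmán and M. Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. arXiv:2609.21880.
11. *Dimension-adaptive accuracy certificates for convex optimization*. arXiv:2610.11448.
12. S. Tarasov, L. Khachiyan and I. Erlikh. The method of inscribed ellipsoids. *Soviet Math. Dokl.* 37, 1988. See also L. Khachiyan, An inequality for the volume of inscribed ellipsoids, *Discrete Comput. Geom.* 5, 1990.
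13. S. Bubeck and Y. T. Lee. Black-box optimization with a politician. *ICML*, 2016.
14. K. Crammer, M. Dredze and F. Pereira. Exact convex confidence-weighted learning. *NIPS*, 2008.
15. P. Wolfe. A method of conjugate subgradients for minimizing nondifferentiable functions. *Math. Program. Study* 3, 1975.
16. O. Devolder, F. Glineur and Yu. Nesterov. First-order methods of smooth convex optimization with inexact oracle. *Math. Program.* 146, 2014.
17. C. Guzmán and A. Nemirovski. On lower complexity bounds for large-scale smooth convex optimization. *J. Complexity* 31, 2015.
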